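\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{Definition}{Definition}
\newtheorem*{Remark}{Remark}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\sltwo}{\mathfrak{sl}_2}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\PSU}{PSU}
\DeclareMathOperator{\Sz}{Sz}
\DeclareMathOperator{\Ree}{Ree}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\orth}{orth}

\begin{document}

\title{Property $(T)$ and Selberg's property for groups of rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

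\begin{abstract}
We construct finitely presented groups with property $(T)$ which map onto
infinitely many Suzuki groups and infinitely many Ree groups. It follows that
$A_1$ is the only Lie type in which every Kazhdan group has finitely many simple
quotients. We also obtain explicit expanding generators of $\Sz(2^m)$ for all odd
multiples $m$ of $5$. In type $A_1$ we extend Selberg's theorem from $\Z$ to an
arbitrary finitely generated commutative ring $R$: one finite set of elementary
matrices makes all finite groups $\SL_2(R/I)$ into expanders. Finally, we construct
a group with property $(\tau)$ which maps onto all groups $\PSU_3(q)$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The main results}
All rings below are commutative and have a unit. Ershov, Jaikin-Zapirain and
Kassabov \cite{EJK} established property $(T)$ for elementary Chevalley groups of
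rank at least $2$ over finitely generated rings, and for many of their twisted
forms. They deduced that a single Kazhdan group maps onto every finite simple
group of Lie type of rank at least $2$. In rank one they conjectured the opposite
behaviour: a Kazhdan group should map onto only finitely many of the groups
$$\PSL_2(q),\qquad \PSU_3(q),\qquad \Sz(q)={}^2B_2(q),\qquad \Ree(q)={}^2G_2(q)$$
\cite[Conjecture~9.2(b)]{EJK}. This is true for $\PSL_2(q)$ \cite[\S~9.5]{EJK}.
It fails for $\PSU_3(q)$ for a classical reason, since these groups occur as
congruence quotients of lattices in $\SL_3$. That reason does not apply to Suzuki
and Ree groups, which have no forms over global fields. Our first theorem shows that the
conjecture fails for them too.

\begin{Theorem}\label{thm:main}
Let $q$ be an odd power of a prime $p$, and suppose that either
\begin{itemize}
\item[(a)] $G=\Sz$, $p=2$ and $q\geq 32$, or
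\item[(b)] $G=\Ree$, $p=3$ and $q$ exceeds a certain absolute constant.
\end{itemize}
Then there is a finitely presented group $\Gamma(q)$ with property $(T)$ which
maps onto $G(Q)$ for every odd power $Q$ of $q$. In fact, if $Q=p^m$, then
$\Gamma(q)$ maps onto the direct product of $\lfloor Q/2m\rfloor$ copies of $G(Q)$.
\end{Theorem}

\begin{Corollary}\label{cor:types}
Fix a Lie type, twisted or not. There is a Kazhdan group which maps onto
infinitely many finite simple groups of this type if and only if the type is not $A_1$.
\end{Corollary}

In type $A_1$ the substitute for property $(T)$ is \emph{Selberg's property}, that
is, a uniform Kazhdan constant for the congruence quotients. It holds over $\Z$
by Selberg's theorem \cite{Sel} and over $\F_p[t]$ by Drinfeld's theorem \cite{Dr}.
Our second result covers all finitely generated rings, and so supplies the
counterpart of \cite[Theorem~1.1]{EJK} for the one root system omitted there.

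\begin{Theorem}\label{thm:selberg}
Let $R$ be a finitely generated ring. There are a finite set $S\subset\SL_2(R)$
of elementary matrices and $\kappa>0$ such that
$$\kappa(\SL_2(A),S)\geq\kappa$$
for every finite quotient ring $A$ of $R$. For $R=\Z[t]$ one can take
$$S=\left\{\begin{pmatrix}1&0\\1&1\end{pmatrix}\right\}\cup
\left\{\begin{pmatrix}1&t^i\\0&1\end{pmatrix}: 0\leq i\leq 4\right\}.$$
\end{Theorem}

\begin{Remark}
Nothing is assumed about $A$. It may have nilpotent elements, many local factors
and small residue fields. Thus the six displayed matrices give expanders in all
groups $\SL_2(\F_q)$, uniformly in $q$ and in the choice of a generator $t$ of the
field. They also have a spectral gap in the compact groups $\SL_2(\Z_p[[t]])$.
\end{Remark}

\subsection{Expansion in rank one: summary of prior work}
Kassabov, Lubotzky and Nikolov \cite{KLN} proved that the finite simple groups
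other than the Suzuki groups form a family of expanders. For $\SL_2(q)$ they
combined the theorems of Selberg and Drinfeld, using generators adapted to each
field (see also \cite{Lu}). The other groups of bounded rank were written as
bounded products of copies of $\SL_2(q)$ or $\PSL_2(q)$. Suzuki groups have no
such subgroups. Breuillard, Green and Tao \cite{BGT} later showed that random pairs
expand in $\Sz(q)$, but their argument exhibits no generators and gives no explicit
constant. More recent work includes uniform expansion for almost all prime fields,
by Becker and Breuillard \cite{BB}, and expansion in direct powers of groups of Lie
type, by Lubotzky and Shomroni \cite{LS}. Direct powers of $\SL_2(q)$ are among the
groups in Theorem~\ref{thm:selberg}.

Groups generated by three finite subgroups have already been a source of Kazhdan
groups with many simple quotients; see Caprace, Conder, Kaluba and Witzel
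\cite{CCKW} and Caprace and Kassabov \cite{CK}. Unitary groups were obtained as
quotients of Curtis--Tits amalgams by Blok, Hoffman and Vdovina \cite{BHVd}. To
our knowledge, no Kazhdan group with infinitely many Suzuki or Ree quotients was
known.

\subsection{Triangles of subfield subgroups}
The group $\Sz(Q)$ acts doubly transitively on $Q^2+1$ points, and the stabilizer
of two points has order $Q-1$. So there are about $Q$ orbits on triples of points.
The group $\PSL_2(Q)$, in contrast, has at most two orbits on triples. This
difference is what we exploit.

At each of three points we choose an elementary abelian group of order $q$ fixing
that point, in such a way that any two of the three groups generate a copy of
$\Sz(q)$. The resulting triangle of groups does not depend on $Q$. The position of
the third point is a free parameter, and for most of its values the three groups
generate $\Sz(Q)$. The deformation is an instance of bending along the centralizer
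of an edge group. Property $(T)$ then follows from the almost orthogonality method
of Dymara and Januszkiewicz \cite{DJ}, as developed in \cite{EJ,Ka2}, once we have
estimated one angle in the fixed finite group $\Sz(q)$. Ree groups are handled by
a triangle with unequal sides.

\subsection{Adding one variable at a time}
Theorem~\ref{thm:selberg} is proved by induction on the number of generators of the
ring. If it holds for $R_0$, then an almost invariant vector is almost invariant
under the whole of $\SL_2(A_0)$, for any finite quotient $A_0$ of $R_0$. We may then
treat $A_0$ as a ring of constants and pass to $A_0[t]$. A composition series of
$A_0$ splits the problem into two cases. A field direct factor is handled by
Drinfeld's theorem. A square-zero ideal produces an abelian normal subgroup, and
is handled by a variant of the valuation argument of Burger, Shalom and Kassabov
\cite{Bu,Sh,Ka1}. Both estimates are independent of the residue field, and no loss
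accumulates along the series.

\subsection{Application to expanders and mother groups}
The proof of Theorem~\ref{thm:main}(a) is effective.

\begin{Corollary}\label{cor:explicit}
For every odd multiple $m$ of $5$ there is an explicit generating set of
$\Sz(2^m)$, consisting of $93$ involutions, whose Cayley graph has normalized
spectral gap at least $1/80$.
\end{Corollary}

Following \cite{EJK}, call a group a \emph{mother group} for a family if it maps
onto each member. Conjecture~9.2(a) of that paper asks for a mother group with
property $(\tau)$ for all non-abelian finite simple groups. It was proved there
for alternating groups and in rank at least $2$. We add all unitary groups of rank
one and most Suzuki and Ree groups.

\begin{Theorem}\label{thm:mother}
There is an absolute constant $s_0$ with the following property. For every $M$
there is a group with property $(\tau)$ which maps onto every non-abelian finite
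simple group, except possibly the groups $\PSL_2(q)$ and those groups $\Sz(2^m)$
and $\Ree(3^m)$ for which $m$ has no divisor in $[s_0,M]$.
\end{Theorem}

The density of the excluded exponents $m$ tends to $0$ as $M\to\infty$.

\medskip\noindent{\bf A concluding remark.}
We do not settle Conjecture~9.2(a) in full. Our triangles need a subfield of
moderate size, so they do not reach $\Sz(2^m)$ and $\Ree(3^m)$ as $m$ runs over the
primes. For $\PSL_2(q)$, Theorem~\ref{thm:selberg} controls congruence quotients
only, while property $(\tau)$ concerns all finite quotients.

\section{Preliminaries}

\subsection{Almost invariant vectors}
All representations are unitary, and we refer to \cite{BHV} for Kazhdan constants
and property $(T)$. For a subgroup $X$ of a group acting on $V$, we write $e_X$ for
the orthogonal projection onto $V^X$. A unit vector $v$ is
\emph{$(S,\delta)$-invariant} if $\|sv-v\|\leq\delta$ for all $s\in S$. We use the
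following standard facts without comment.
\begin{itemize}
\item Such a vector is moved by at most $n\delta$ by a product of $n$ elements of
$S\cup S^{-1}$.
\item If $v$ is $(X,\delta)$-invariant, then $\|v-e_Xv\|\leq\delta$. Conversely, $v$
is always $(X,2\|v-e_Xv\|)$-invariant.
\item If $S\subseteq X$ and $v$ is $(S,\delta)$-invariant, then
$\|v-e_Xv\|\leq\delta/\kappa(X,S)$.
\end{itemize}

\subsection{Orthogonality constants and a spectral criterion}
\begin{Definition}
If the subgroups $X$ and $Y$ generate a finite group, let $\orth(X,Y)$ be the
maximum of $\|e_Xe_Y\|$ over the non-trivial irreducible representations of
$\la X,Y\ra$.
\end{Definition}

This quantity does not increase when we pass to a quotient. The following
criterion is a simple case of those in \cite{EJ,Ka2}. The short proof is the one
used for spin chains in \cite{FNW}.

\begin{Lemma}\label{lem:criterion}
Let $\Gamma=\la X_1,X_2,X_3\ra$, where each $\la X_i,X_j\ra$ is finite. Put
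$\eps_{ij}=\orth(X_i,X_j)$, and assume that
$\eta=\max_i\sum_{j\neq i}\eps_{ij}<1$. Then
$$\sum_{i=1}^3(1-e_{X_i})\geq 1-\eta$$
in every representation of $\Gamma$ without invariant vectors. In particular,
$\Gamma$ has property $(T)$.
\end{Lemma}

\begin{proof}
Put $P_i=1-e_{X_i}$ and $\Delta=P_1+P_2+P_3$. The operator $P_i+P_j$ vanishes on
the vectors fixed by $\la X_i,X_j\ra$. On their orthogonal complement we have
$\|e_{X_i}+e_{X_j}\|\leq 1+\eps_{ij}$, so there $P_i+P_j\geq 1-\eps_{ij}$. Hence
$(P_i+P_j)^2\geq(1-\eps_{ij})(P_i+P_j)$, that is,
$$P_iP_j+P_jP_i\geq-\eps_{ij}(P_i+P_j).$$
Summing over the three pairs gives $\Delta^2\geq(1-\eta)\Delta$. The kernel of
$\Delta$ is $V^\Gamma=0$, and the result follows.
\end{proof}

\subsection{An estimate from one double coset}
\begin{Lemma}\label{lem:coset}
Let $X$ and $Y$ be subgroups of a finite group $G$, both normalized by an abelian
subgroup $T$ which is transitive on $Y\setminus\{1\}$. Put $H=TX$, and let
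$1\neq y\in Y$. In any irreducible representation of $G$ of dimension $d$,
$$\|e_Xe_Y\|^2\leq\frac1{|Y|}+\Bigl(1-\frac1{|Y|}\Bigr)\sqrt{\frac{|G|}{d\,|HyH|}}.$$
\end{Lemma}

\begin{proof}
We may assume that $e_Xe_Y\neq0$. The operator $e_Xe_Ye_X$ commutes with $T$, so its
top eigenspace contains a unit eigenvector $v\in V^X$ for $T$. Put
$\varphi(g)=\la gv,v\ra$. Then $\varphi$ is invariant under conjugation by $T$, whence
$$\|e_Xe_Y\|^2=\la e_Yv,v\ra=\frac1{|Y|}+\Bigl(1-\frac1{|Y|}\Bigr)\varphi(y).$$
Since $H$ preserves the line through $v$, the function $|\varphi|$ is constant on
$HyH$. Schur orthogonality gives
$|HyH|\,|\varphi(y)|^2\leq\sum_{g}|\varphi(g)|^2=|G|/d$.
\end{proof}

\section{Suzuki and Ree groups}\label{sec:structure}

\subsection{Structure}
In this section and the next, $G=\Sz$ and $p=2$, or $G=\Ree$ and $p=3$. The letters
$q,q',Q$ denote odd powers of $p$, with $\F_q\subseteq\F_Q$ and $q\geq 27$.
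We need the following known facts. They can be found in \cite{Su} for Suzuki
groups, in \cite{Wa,Kl} for Ree groups, and in coordinates in \cite[\S~7.7]{DM}.

\begin{itemize}
\item[(F1)] $G(Q)$ is simple and acts doubly transitively on a set $\Omega$. The
stabilizer of a point $\infty$ is $B=TU$. Here $U$ is a Sylow $p$-subgroup which
acts regularly on $\Omega\setminus\{\infty\}$, and $T$, the stabilizer of $\infty$
and of a second point $0$, is cyclic of order $Q-1$. An involution $w\in G(p)$
exchanges $0$ and $\infty$ and inverts $T$. Every element outside $B$ can be
written uniquely as $awtb$ with $a,b\in U$ and $t\in T$.

\item[(F2)] Let $Z$ be the centre of $U$ and $D=[U,U]$. Then $|Z|=Q$ and
$Z\subseteq D$. In the Suzuki case $|U|=Q^2$ and $D=Z$. In the Ree case $|U|=Q^3$
and $D$ is abelian of order $Q^2$. The group $T$ acts simply transitively on the
non-trivial elements of $Z$, and also on those of $U/D$.

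\item[(F3)] If $1\neq z\in Z$, then $wz0\notin D0$. Indeed, $Z$ consists of the
elements of $U$ whose only non-zero coordinate is the last one, say $c$, and $D$ is
given by the vanishing of the first coordinate. The first coordinate of $wz0$ is
$c^{1-\theta}$ in the Suzuki case and $c^{\theta-2}$ in the Ree case, where
$\theta$ is the field automorphism with $c^{\theta^2}=c^p$.

\item[(F4)] For a subfield $\F_{q'}$, denote by $U(q'),T(q'),Z(q'),D(q')$ the
intersections of the above subgroups with $G(q')$. They play the same roles in
$G(q')$, which acts on $\Omega(q')=\{\infty\}\cup U(q')0$. The automorphism group
of $G(Q)$ is generated by inner and field automorphisms.

\item[(F5)] A maximal subgroup of $G(Q)$ is a point stabilizer, a conjugate of
$G(q')$ for a proper subfield $\F_{q'}$, the centralizer of an involution in the
Ree case, or a group whose Sylow $p$-subgroups have order at most $4$.

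\item[(F6)] Put $r=\sqrt{2q}$. The non-trivial irreducible characters of $\Sz(q)$
have degrees $q^2$, $q^2+1$, $(q-1)(q\pm r+1)$ and $r(q-1)/2$. Those of the last
degree take the value $-r/2$ on involutions. The non-trivial irreducible
characters of $\Ree(q)$ have degree at least $q^2-q+1$.
\end{itemize}

By (F1), a non-trivial $p$-element fixes exactly one point. By (F2), the
centralizer of a non-trivial element of $Z$ is $U$. We put $Y(q)=wZ(q)w$.

\begin{Lemma}\label{lem:over}
Every subgroup $L$ of $G(Q)$ containing $Z(q)$ and $Y(q)$ equals $G(q')$ for some
field $\F_q\subseteq\F_{q'}\subseteq\F_Q$. In particular, $Z(q)$ and $Y(q)$ generate $G(q)$.
\end{Lemma}

\begin{proof}
Suppose that $L$ lies in a maximal subgroup $M$. The group $L$ fixes no point, has
order divisible by $q$, and in the Ree case centralizes no involution. By (F5),
$M=gG(q')g^{-1}$ for some $g$ and some proper subfield $\F_{q'}$.

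The points $\infty$ and $0$ are fixed by non-trivial $p$-elements of $M$, so they
lie in $g\Omega(q')$. Since $G(q')$ is doubly transitive on $\Omega(q')$, we may
assume that $g\in T$. Then $gZ(q')g^{-1}=M\cap Z$ contains $Z(p)$, so $g$ conjugates
one non-trivial element of $Z(q')$ to another. By (F2), $g\in T(q')$. Thus
$M=G(q')$, and $Z(q)\subseteq Z(q')$ gives $\F_q\subseteq\F_{q'}$. We conclude by
induction on $Q$.
\end{proof}

\subsection{Orthogonality constants}
\begin{Proposition}\label{prop:angles}
The following hold.
\begin{itemize}
\item[(a)] In $\Sz(q)$ we have
$\orth(Z(q),Y(q))^2\leq\bigl(1+\sqrt{q+\sqrt{2q}+1}\,\bigr)/q$.
\item[(b)] In $\Ree(q)$ we have $\orth(D(q),Y(q))^2\leq 2/\sqrt q$.
\item[(c)] In $\Ree(q)$ we have $\orth(Z(q),Y(q))\leq 1-c$, where $c>0$ is an
absolute constant.
\end{itemize}
\end{Proposition}

\begin{proof}
Here we work in $G(q)$ and omit $q$ from the notation for its subgroups. For (a)
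and (b) we apply Lemma~\ref{lem:coset} with $X=D$ and $H=TD$.

Let $1\neq y\in Y$. By (F3), $y\infty=a0$ with $a\in U\setminus D$. An element of
$H\cap yHy^{-1}$ fixes $\infty$ and $a0$, so it equals $ata^{-1}$ with $t\in T$.
Since it lies in $TD$, the element $t$ fixes the coset $aD$, and $t=1$ by (F2).
Therefore $|HyH|=|H|^2$.

(a) The characters of degree $r(q-1)/2$ sum to zero over $Z$, so the corresponding
representations have no $Z$-invariant vectors. For the others
$d\geq(q-1)(q-r+1)$. Since $q^2+1=(q+r+1)(q-r+1)$, we get
$$\frac{|G|}{d\,|H|^2}=\frac{q^2+1}{d\,(q-1)}\leq\frac{q+r+1}{(q-1)^2}.$$
Lemma~\ref{lem:coset} now gives the stated bound.

(b) This time
$$\frac{|G|}{d\,|H|^2}\leq\frac{q^3(q^3+1)(q-1)}{(q^2-q+1)\,q^4(q-1)^2}
=\frac{q+1}{q(q-1)},$$
and the bound follows in the same way.

(c) We use the product theorem \cite[Theorem~2]{PS}: if $E$ generates a finite
simple group $G$ of Lie type, then $E^3=G$ or $|E^3|>|E|^{1+\eps}$, where $\eps>0$
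depends only on the rank. The set $E=Z\cup Y$ generates $G$, and
$|E|\geq|G|^{1/7}$. Hence $E^n=G$ for an absolute constant $n$.

Let $v\in V^Z$ and $v'\in V^Y$ be unit vectors in a representation without
invariant vectors, and put $\delta=\|v-v'\|$. Then $v$ is $(E,2\delta)$-invariant,
and so $(G,2n\delta)$-invariant. Thus $2n\delta\geq1$, and
$\operatorname{Re}\la v,v'\ra\leq1-1/(8n^2)$.
\end{proof}

\section{Property $(T)$ for triangles of Suzuki and Ree groups}

\subsection{The groups $\Gamma(q)$}
Let $I=\{n\in T:n^2=1\}$. This is a subgroup of $T(p)$, of order $1$ in the Suzuki
case and $2$ in the Ree case.

\begin{Definition}
Let $X_1$ and $X_2$ be copies of $Z(q)$, and let $X_3$ be a copy of $D(q)$. For
$n\in I$ consider the following three homomorphisms to $G(q)$:
\begin{itemize}
\item for $i=1,2$, the map on $X_i*X_3$ which is $z\mapsto wzw$ on $X_i$ and the
inclusion on $X_3$;
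\item the map on $X_1*X_2$ which is the inclusion on $X_1$ and
$z\mapsto wnzn^{-1}w$ on $X_2$.
\end{itemize}
Let $\Gamma_n(q)$ be the quotient of $X_1*X_2*X_3$ by the normal closure of their
kernels, and put $\Gamma(q)=\prod_{n\in I}\Gamma_n(q)$.
\end{Definition}

Each kernel has finite index in a finitely generated group, so $\Gamma(q)$ is
finitely presented.

\begin{Proposition}\label{prop:T}
Under the hypotheses of Theorem~\ref{thm:main}, the group $\Gamma(q)$ has property $(T)$.
\end{Proposition}

\begin{proof}
We apply Lemma~\ref{lem:criterion} to each $\Gamma_n(q)$. In the Suzuki case all
three constants $\eps_{ij}$ are bounded by Proposition~\ref{prop:angles}(a). That
bound decreases with $q$, so for $q\geq32$
\begin{equation}\label{eq:32}
\eps_{ij}^2\leq\frac{1+\sqrt{41}}{32}<0.481^2,\qquad 1-\eta>0.038.
\end{equation}
In the Ree case $\eps_{12}\leq1-c$ and $\eps_{13},\eps_{23}\leq\sqrt2\,q^{-1/4}$,
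so $\eta<1$ for large $q$.
\end{proof}

\subsection{Bending}
Let $C=U$ in the Suzuki case and $C=D$ in the Ree case. In both cases $C$ is a
$T$-invariant subgroup of order $Q^2$ which centralizes $D$. For $1\neq u\in U$
define $n(u)\in T$ by
\begin{equation}\label{eq:bruhat}
wuw=a\,w\,n(u)\,b,\qquad a,b\in U.
\end{equation}
Since $w$ inverts $T$, conjugating this identity shows that
\begin{equation}\label{eq:norm}
n(tut^{-1})=t^2n(u)\qquad(t\in T).
\end{equation}
Let $\mathcal U(Q)$ be the set of all $u\in C\setminus\{1\}$ with $n(u)\in I$.

\begin{Proposition}\label{prop:bend}
Let $u\in\mathcal U(Q)$ and $n=n(u)$. There is a homomorphism
$\pi_u:\Gamma_n(q)\to G(Q)$ which is given by $z\mapsto wzw$ on $X_1$, by
$z\mapsto uwzwu^{-1}$ on $X_2$, and by the inclusion on $X_3$. It is surjective
unless $u\in U(q')$ for some field $\F_q\subseteq\F_{q'}\subsetneq\F_Q$.
\end{Proposition}

\begin{proof}
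It suffices to check that on each $X_i*X_j$ the given map is conjugate in $G(Q)$ to
the defining one. For $X_1*X_3$ the two maps are equal. For $X_2*X_3$ they are
conjugate by $u$, because $u$ centralizes $D$.

Consider $X_1*X_2$, and conjugate the given map by $w$. On $X_1$ it becomes the
inclusion, which can be written as $z\mapsto aza^{-1}$ since $Z$ is central in $U$.
By \eqref{eq:bruhat}, on $X_2$ it becomes
$$z\mapsto(awnb)\,z\,(awnb)^{-1}=a\,(wnzn^{-1}w)\,a^{-1}.$$
This is the defining map conjugated by $a$. So $\pi_u$ is well defined.

The image of $\pi_u$ contains $Z(q)$ and $Y(q)$. By Lemma~\ref{lem:over} it equals
$G(q')$ for an intermediate field $\F_{q'}$. The point $u0$ is fixed by the
non-trivial $p$-group $\pi_u(X_2)$, so it lies in $\Omega(q')$. Hence $u\in U(q')$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
By Proposition~\ref{prop:T} it remains to produce the quotients. The order of $T$ is
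not divisible by $4$. So by \eqref{eq:norm}, for each $u\in C\setminus\{1\}$ there
are exactly $|I|$ elements $t\in T$ with $tut^{-1}\in\mathcal U(Q)$. Counting the
pairs $(t,u)$ gives
$$|\mathcal U(Q)|=|I|\,\frac{Q^2-1}{Q-1}=|I|\,(Q+1).$$
The same count applies to each intermediate field. A proper subfield has
$q'\leq Q^{1/3}$, so the sum of the numbers $q'+1$ is at most
$Q^{1/3}(Q^{1/3}+1)\leq Q/2$. By Proposition~\ref{prop:bend}, at least $Q/2$
elements $u$ give epimorphisms $\Gamma(q)\to G(Q)$.

Suppose that two of them, $\pi_u$ and $\pi_{u'}$, have the same kernel. Then they are
defined on the same factor $\Gamma_n(q)$, and $\pi_{u'}=\sigma\pi_u$ for an
automorphism $\sigma$ of $G(Q)$. This automorphism fixes $Z(q)$ and $Y(q)$
pointwise. The centralizer of these two groups in $G(Q)$ is $U\cap wUw=1$, so by
(F4) there are at most $m$ such automorphisms. Moreover, $u$ and $\sigma$ determine
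$\pi_{u'}(X_2)$, hence its fixed point $u'0$, hence $u'$. So there are at least
$Q/2m$ distinct kernels. Since $G(Q)$ is non-abelian and simple, $\Gamma(q)$ maps
onto the product of the corresponding quotients. \qed

\begin{proof}[Proof of Corollary~\ref{cor:explicit}]
Take $q=32$ and $Q=2^m$. Let $u_0\in U(2)$ have order $4$, and let $z\in Z$ be an
element whose last coordinate generates the field $\F_Q$. Let $t$ be the square
root of $n(u_0z)^{-1}$ in the odd order group $T$, and put $u=tu_0zt^{-1}$. Then
$n(u)=1$ by \eqref{eq:norm}. If $u\in U(q')$, then the action on $U/D$ shows that
$t\in T(q')$, so $z\in Z(q')$ and $q'=Q$. Hence $\pi_u$ is surjective.

Take as generators the $93$ involutions in
$$Y(32)\ \cup\ uY(32)u^{-1}\ \cup\ Z(32).$$
The normalized Laplacian of the Cayley graph is $\frac{32}{93}\sum_i(1-e_{X_i})$. By
Lemma~\ref{lem:criterion} and \eqref{eq:32}, on functions of mean zero it is at
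least $\frac{32}{93}\cdot0.038>\frac1{80}$.
\end{proof}

\section{Selberg's property for $\SL_2$ over commutative rings}

From now on we write
$$x(c)=\begin{pmatrix}1&c\\0&1\end{pmatrix},\qquad
y(c)=\begin{pmatrix}1&0\\c&1\end{pmatrix},\qquad
h(u)=\begin{pmatrix}u&0\\0&u^{-1}\end{pmatrix}.$$
For a finite ring $A$ the group $\SL_2(A)$ is generated by elementary matrices, so it
maps onto $\SL_2$ of every quotient of $A$.

\subsection{One variable over a finite ring}
Let $k$ be a field with $r$ elements, and let $\mathcal T$ be the $(r+1)$-regular
tree of $\SL_2(k((1/t)))$. The group $\Lambda=\SL_2(k[t])$ acts on $\mathcal T$ with a
ray as fundamental domain \cite[II.1.6]{Se2}. The stabilizers of the vertices of
this ray are
$$\Lambda_0=\SL_2(k),\qquad
\Lambda_n=\{h(u)x(c):u\in k^\times,\ \deg c\leq n\}\quad(n\geq1).$$
We use Drinfeld's theorem \cite{Dr} in the following form, for which see \cite{Mo}.
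For a principal congruence subgroup $\Lambda(f)$, give each vertex of
$\Lambda(f)\backslash\mathcal T$ a mass inversely proportional to the order of its
stabilizer. Then the combinatorial Laplacian is at least $(\sqrt r-1)^2$ on the
square-integrable functions orthogonal to the constants.

Let $V$ be a representation of $\Lambda/\Lambda(f)$ without invariant vectors. An
equivariant map $\mathcal T\to V$ is the same as a sequence of vectors
$v_n\in V^{\Lambda_n}$. If the sequence is finitely supported, the map is
square-integrable on $\Lambda(f)\backslash\mathcal T$. Its mean is invariant, hence
zero. So
\begin{equation}\label{eq:drinfeld}
\sum_{n\geq0}\frac{\|v_n-v_{n+1}\|^2}{|\Lambda_n\cap\Lambda_{n+1}|}
\ \geq\ (\sqrt r-1)^2\sum_{n\geq0}\frac{\|v_n\|^2}{|\Lambda_n|}.
\end{equation}

\begin{Proposition}\label{prop:onevar}
Let $A_0$ be a finite ring and $A=A_0[t]/(f)$, where $f$ is monic and non-constant.
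Consider the subgroups
$$K=\SL_2(A_0),\qquad X=\{x(c):c\in A_0[t],\ \deg c\leq4\}$$
of $\SL_2(A)$. In every representation of $\SL_2(A)$ without invariant vectors,
$$(1-e_K)+(1-e_X)\geq 200^{-2}.$$
\end{Proposition}

\begin{proof}
Choose a composition series $A_0=J_0\supset J_1\supset\dots\supset J_l=0$ of ideals,
and let $N_i$ be the kernel of $\SL_2(A)\to\SL_2(A/J_iA)$. The representation $V$ is
the orthogonal sum of the invariant subspaces $V^{N_{i+1}}\ominus V^{N_i}$, and it
is enough to treat each of them. After replacing $A_0$ by $A_0/J_{i+1}$, we may
therefore assume that $A_0$ has a minimal ideal $J$ such that the kernel $N$ of
$\SL_2(A)\to\SL_2(A/JA)$ has no invariant vectors in $V$. As a module, $J$ is
isomorphic to a residue field $k$ of $A_0$. Put $r=|k|$.

Suppose that the inequality fails. Then there is a unit vector $v$ which is
$(K\cup X,\delta)$-invariant with $\delta=1/100$.

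\smallskip
\emph{Case 1: $J^2=J$.} Here $J\cong k$ is a direct factor of $A_0$, and
$N=\SL_2(k[t]/(f))$. Let $\Lambda$ act on $V$ through $N$. For $n\leq4$ the image of
$\Lambda_n$ lies in $KX$, so the vector $v_n=e_{\Lambda_n}v$ satisfies
$\|v_n-v\|\leq2\delta$. Put $v_n=0$ for $n>4$.

We have $|\Lambda_0\cap\Lambda_1|=r(r-1)$, and
$|\Lambda_n\cap\Lambda_{n+1}|=|\Lambda_n|=(r-1)r^{n+1}$ for $n\geq1$. Multiply
\eqref{eq:drinfeld} by $|\Lambda_1|$ and keep only the term $n=1$ on the right. This gives
$$16\delta^2(r+1+r^{-1}+r^{-2})+r^{-3}\geq(\sqrt r-1)^2(1-2\delta)^2.$$
Dividing by $r$ and using $r\geq2$, we obtain
$$32\delta^2+\tfrac1{16}\geq(1-2^{-1/2})^2(1-2\delta)^2.$$
The left side is below $0.07$ and the right side is above $0.08$, a contradiction.

\smallskip
\emph{Case 2: $J^2=0$.} Since $A$ is free over $A_0$, we have $JA\cong k[t]/(f)$. So
$N$ is abelian, and it is a quotient of the additive group $L=\sltwo(k[t])$. The
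quotient map intertwines the adjoint action of $\SL_2(A_0[t])$, through
$\SL_2(k[t])$, with conjugation.

Let $\mu$ be the spectral measure of $v$, viewed as a finitely supported
probability measure on the characters of $L$. It gives no mass to the trivial
character. For $g\in K\cup X$ and any set $\Theta$ of characters,
\begin{equation}\label{eq:measure}
|\mu(g\Theta)-\mu(\Theta)|\leq2\delta.
\end{equation}
For a non-trivial character $\chi$, let $\nu(\chi)$ be the least $n$ such that
$\chi$ is non-trivial on $t^n\sltwo(k)$.

Write $\mathsf e=E_{12}$, $\mathsf f=E_{21}$ and $\mathsf h=E_{11}-E_{22}$. The line
$k\mathsf e$ has $r+1$ conjugates under $\SL_2(k)$, and any three of them span
$\sltwo(k)$. Indeed, by triple transitivity of $\mathrm{PGL}_2(k)$ it suffices to
check this for $\mathsf e$, $\mathsf f$ and $\mathsf f+\mathsf h-\mathsf e$, where it
is clear in every characteristic. We draw two conclusions.

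First, the elements of $L$ of degree at most $3$ form a group whose image lies in a
product of three $K$-conjugates of $X$. They move $v$ by at most $9\delta$, so
$$\mu(\{\nu\leq3\})\leq81\delta^2.$$

Second, let $\Theta$ be the set of non-trivial $\chi$ such that $\nu(\chi)\geq4$ and
$\chi$ is non-trivial on $t^{\nu(\chi)}k\mathsf e$. The group $K$ preserves $\nu$. If
$\nu(\chi)\geq4$, then $g\chi\in\Theta$ for a proportion at least
$(r-1)/(r+1)\geq1/3$ of the elements $g\in K$. Averaging \eqref{eq:measure} over
$K$ gives
$$\mu(\Theta)\geq\tfrac13(1-81\delta^2)-2\delta>0.31.$$

We now bound $\mu(\Theta)$ from above. Let $\chi\in\Theta$ and $n=\nu(\chi)$, and let
$0\neq c\in kt+kt^2$ have degree $j$ and leading coefficient $\gamma$. We have
$\Ad(x(c))\mathsf f=\mathsf f+c\mathsf h-c^2\mathsf e$. Since $\chi$ is trivial in
degrees below $n$, for $\lambda\in k$ we get
$$\chi\bigl(\Ad(x(c))\,\lambda t^{n-2j}\mathsf f\bigr)=\chi(-\lambda\gamma^2t^n\mathsf e).$$
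This is different from $1$ for some $\lambda$. Hence
$\nu(\chi\circ\Ad x(c))<\nu(\chi)$. If $\chi\circ\Ad x(c)$ also belonged to $\Theta$,
the same argument applied to $-c$ would give the reverse inequality. So the
$r^2\geq4$ translates of $\Theta$ by the elements $x(c)$, $c\in kt+kt^2$, are pairwise
disjoint. By \eqref{eq:measure}, $\mu(\Theta)\leq\frac14+2\delta=0.27$, a contradiction.
\end{proof}

\subsection{Sums of squares of units}
To use Proposition~\ref{prop:onevar} we must reach $X$ from $K$ and finitely many
further elements in a bounded number of steps. The next lemma does this. Its proof
has to allow for small residue fields.

\begin{Lemma}\label{lem:squares}
Let $R$ be a finitely generated ring. There are a finite set $\Sigma\subset R$ and an
integer $C$ such that, in every finite quotient $A$ of $R$, each element is a sum of
at most $C$ terms $\pm\sigma u^2$ with $\sigma\in\Sigma$ and $u\in A^\times$.
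\end{Lemma}

\begin{proof}
Let $\mathfrak m$ be the intersection of the finitely many maximal ideals of $R$ of
index at most $4$, with $\mathfrak m=R$ if there are none. Say that it has $n$
generators. Denote by $W_j\subseteq A$ the set of sums of at most $j$ terms $\pm u^2$
with $u\in A^\times$.

For $a,b\in\mathfrak mA$ there is $u\in A$ such that $u$, $u+a$, $u+b$ and $u+a+b$ are
units. Indeed, in a local factor with at least $5$ residues we need only avoid four
of them. In any other local factor $a$ and $b$ are nilpotent, and we take $u=1$. Thus
$$2ab=(u+a+b)^2-(u+a)^2-(u+b)^2+u^2\in W_4,$$
and so $2\mathfrak m^2A\subseteq W_{4n}$. For $a\in\mathfrak m^2A$ it follows that
$$a^2=(u+a)^2-u^2-2ua\in W_{4n+2}.$$

Let $\Sigma_0$ be the set of square-free monomials, including $1$, in a finite
generating set of $R$. Every $a\in A$ can be written as
$\sum_{\sigma\in\Sigma_0}\sigma a_\sigma^2+2b$. Let $z_1,\dots,z_l$ generate the ideal
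$\mathfrak m^2$. Then
$$z_i^2a=\sum_{\sigma\in\Sigma_0}\sigma(z_ia_\sigma)^2+2z_i^2b$$
is a bounded sum of terms $\pm\sigma u^2$ with $\sigma\in\Sigma_0$. The same is then
true of every element of $\mathfrak aA$, where $\mathfrak a=(z_1^2,\dots,z_l^2)$. This
ideal contains a power of $\mathfrak m$, so it has finite index in $R$. Let $\Sigma$
consist of $\Sigma_0$ and a set of coset representatives of $\mathfrak a$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:selberg}}
It suffices to treat $R=\Z[t_1,\dots,t_d]$, and we argue by induction on $d$. For
$d=0$ the assertion, with $S=\{x(1),y(1)\}$, is the usual consequence of Selberg's
theorem \cite{Sel}.

Let $R=R_0[t]$, and assume the result for $R_0$ with a set $S_0$ and a constant
$\kappa_0$. Take $\Sigma$ and $C$ from Lemma~\ref{lem:squares} for $R_0$, and put
$$S=S_0\cup\{x(\sigma t^i):\sigma\in\Sigma,\ 0\leq i\leq4\}.$$
Every finite quotient of $R$ is a quotient of a ring $A=A_0[t]/(f)$, where $A_0$ is a
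finite quotient of $R_0$ and $f$ is monic. So we may assume that $A$ has this form.

Let $v$ be an $(S,\delta)$-invariant unit vector in a representation of $\SL_2(A)$
without invariant vectors. By induction $v$ is $(K,2\delta/\kappa_0)$-invariant. For
$u\in A_0^\times$ we have $h(u)\in K$ and
$$x(\pm\sigma u^2t^i)=h(u)\,x(\sigma t^i)^{\pm1}\,h(u)^{-1}.$$
By Lemma~\ref{lem:squares}, every element of $X$ is therefore a product of at most
$15C$ elements of $K\cup S\cup S^{-1}$. Hence $v$ is $(K\cup X,C'\delta)$-invariant,
where $C'$ depends only on $R_0$. Proposition~\ref{prop:onevar} gives
$2(C'\delta)^2\geq200^{-2}$, which is the required lower bound on $\delta$.

If $R_0=\Z$, then each $x(\sigma t^i)$ is a fixed power of $x(t^i)$. This gives the
last assertion of the theorem. \qed

\section{Application: Mother groups in rank one}

A finite direct product of groups with property $(T)$, or with property $(\tau)$, has
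the same property. So we may split a family into finitely many parts, and we may
ignore finitely many of its members.

\subsection{Unitary groups in a fixed characteristic}\label{sub:fixed}
The following construction is classical. Give $\F_p[t,t^{-1}]$ the involution
$t\mapsto t^{-1}$, whose fixed ring is $\F_p[s]$ with $s=t+t^{-1}$. The place
$s=\infty$ splits in $\F_p(t)$. Hence $\SU_3(\F_p[t,t^{-1}])$ is a lattice in
$\SL_3(\F_p((t)))$, and it has property $(T)$.

For each power $Q$ of $p$, an element of order $Q+1$ in $\F_{Q^2}^\times$ defines an
inert place of $\F_p(s)$ with residue field $\F_Q$. By strong approximation \cite{Pr},
the lattice maps onto $\SU_3(Q)$ for all but finitely many $Q$.

\begin{proof}[Proof of Corollary~\ref{cor:types}]
Types of rank at least $2$ are covered by \cite[Theorem~9.3]{EJK}, type ${}^2A_2$ by
the lattice above, and types ${}^2B_2$ and ${}^2G_2$ by Theorem~\ref{thm:main}. The
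negative statement for $A_1$ is proved in \cite[\S~9.5]{EJK}.
\end{proof}

\subsection{Unitary groups in all characteristics}
For $p\geq5$ we use a triangle whose vertex groups are copies of $\SL_2(\Z[1/6])$.

\begin{Lemma}\label{lem:sl2angle}
Let $n$ be coprime to $6$, and let $U^+$ and $U^-$ be the upper and lower
unitriangular subgroups of $\SL_2(\Z/n\Z)$. Then $\orth(U^+,U^-)\leq1/\sqrt5$.
\end{Lemma}

\begin{proof}
An irreducible representation is a tensor product over the primes dividing $n$. So we
may assume that $n=p^j$, and that the representation does not factor through
$\SL_2(\Z/p^{j-1}\Z)$.

Let $j=1$. As in Lemma~\ref{lem:coset}, it suffices to estimate
$\la e_{U^-}v,v\ra$ for a unit vector $v\in V^{U^+}$ which is an eigenvector of the
diagonal group. Let $w=x(1)y(-1)x(1)$. The elements $y(c)$, $c\neq0$, lie in the
double cosets $U^+h(u)wU^+$, one in each. Hence
$$\la e_{U^-}v,v\ra=\frac1p+\frac1p\sum_{u\in\F_p^\times}\la h(u)wv,v\ra.$$
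The sum vanishes unless the diagonal group fixes $v$. In that case $V$ is the
Steinberg representation and every term equals $-1/p$. So the expression is at
most $1/p$.

Let $j\geq2$. The last congruence subgroup is isomorphic to $\sltwo(\F_p)$ and has no
invariant vectors. The spectral measure of a unit vector $v\in V^{U^+}$ is
$U^+$-invariant, and it is supported on non-zero functionals $\xi$ with
$\xi(\mathsf e)=0$. For such $\xi$ the quantity
$\xi(\Ad(x(c))\mathsf f)=\xi(\mathsf f)+c\,\xi(\mathsf h)$ vanishes for at most one
$c\in\F_p$. So the set $\{\xi(\mathsf f)=0\}$ has measure at most $1/p$. The spectral
measure of any vector in $V^{U^-}$ is supported on this set, and therefore
$\|e_{U^-}v\|^2\leq1/p$.
\end{proof}

\begin{Proposition}\label{prop:unitary}
The family of all simple groups $\PSU_3(Q)$ has a mother group with property $(\tau)$.
\end{Proposition}

\begin{proof}
By \S~\ref{sub:fixed} we need only consider characteristics $p\geq5$. Let
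$X_1,X_2,X_3$ be copies of the additive group of $\Z[1/6]$. For
$(i,j)=(1,2),(2,3),(3,1)$, map $X_i*X_j$ onto $\SL_2(\Z[1/6])$ by $c\mapsto x(-c)$ on
$X_i$ and $c\mapsto y(c)$ on $X_j$. Let $\Gamma$ be the quotient of $X_1*X_2*X_3$ by
the normal closure of the three kernels.

The group $\SL_2(\Z[1/6])$ is finitely generated. Each of its finite quotients factors
through some $\SL_2(\Z/n\Z)$ with $n$ coprime to $6$, by the congruence subgroup
property \cite{Se1}. So it has property $(\tau)$, by Selberg's theorem.

Let $S\subset\Gamma$ be the union of finite generating sets of the three groups
$\la X_i,X_j\ra$. Let $v$ be an $(S,\delta)$-invariant unit vector in a representation
of $\Gamma$ with finite image and without invariant vectors. Then
$\|v-e_{X_i}v\|\leq C\delta$ for each $i$, where $C$ is absolute. Lemmas
\ref{lem:criterion} and \ref{lem:sl2angle}, applied to the image of $\Gamma$, give
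$3C^2\delta^2\geq1-2/\sqrt5$. Thus $\Gamma$ has property $(\tau)$.

Now let $Q$ be a power of $p\geq5$, and let $\zeta\in\F_{Q^2}^\times$ have order $Q+1$.
Consider the skew-hermitian form on $\F_{Q^2}^3$, linear in the first variable, which
is given on a basis by
$$(v_i,v_i)=0,\qquad(v_1,v_2)=(v_2,v_3)=1,\qquad(v_3,v_1)=\zeta.$$
Its determinant is $\zeta-\bar\zeta\neq0$. Put $N_i(v)=(v,v_i)v_i$, and let $c\in X_i$
act by the unitary transvection $1+cN_i$. On the planes with bases $(v_1,v_2)$,
$(v_2,v_3)$ and $(\zeta^{-1}v_3,v_1)$, the corresponding pair of groups acts by
$x(-c)$ and $y(c)$. It acts trivially on the orthogonal line. So we obtain a
homomorphism $\Gamma\to\SU_3(Q)$.

The image is absolutely irreducible. Indeed, a non-zero invariant subspace is not
annihilated by all the $N_i$, so it contains one $v_i$, and then all three. A finite
irreducible subgroup of $\SL_3(\overline{\F}_p)$, $p\geq5$, generated by transvections
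is conjugate to some $\SL_3(q')$ or $\SU_3(q')$ \cite{ZS}. The field generated by the
traces of our group contains $\operatorname{tr}(N_1N_2N_3)=-\bar\zeta$, so it is
$\F_{Q^2}$. The group $\SL_3(Q^2)$ is too large, and hence the image is $\SU_3(Q)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:mother}}
Choose $s_0$ so that Theorem~\ref{thm:main} applies to $q=2^s$ and to $q=3^s$ for
every odd $s\geq s_0$. Take the direct product of the following groups:
\begin{itemize}
\item the groups $\Gamma(2^s)$ and $\Gamma(3^s)$ for odd $s\in[s_0,M]$;
\item the group of Proposition~\ref{prop:unitary};
\item the mother groups for groups of rank at least $2$ and for alternating groups,
given by \cite[Theorems~9.3 and~9.4]{EJK};
\item the sporadic groups, and any of the finitely many other groups still to be covered.
\end{itemize}
This product has property $(\tau)$. By the classification of finite simple groups it
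maps onto every group in the statement. \qed

\end{document}
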